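\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.9cm]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}

\title{Unipotent factorization of holomorphic maps into semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

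\begin{document}
\begin{abstract}
We solve the Gromov--Vaserstein problem for all complex semisimple groups by treating it as a Kneser--Tits problem. We determine the order of growth of the number of factors, and we factor null-homotopic special automorphisms of vector bundles of any rank.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The problem}
Let $G$ be a connected complex semisimple group, and let $U^+,U^-$ be the unipotent radicals of two opposite Borel subgroups. Let $X$ be a finite-dimensional Stein space. A finite product of holomorphic maps $X\to U^\pm$ is null-homotopic. The Gromov--Vaserstein problem asks whether every null-homotopic holomorphic map $X\to G$ is such a product. It is the form that the Kneser--Tits problem takes over the ring $\cO(X)$.

Vaserstein~\cite{Vas} proved the analogous statement for continuous maps into $SL_m$, and Gromov~\cite[3.5.G]{Gro} raised the holomorphic question. For reduced $X$, it was answered for $SL_m$ by Ivarsson--Kutzschebauch~\cite{IK}, for $Sp_4$ by Ivarsson--Kutzschebauch--L{\o}w~\cite{IKL}, and for $Sp_{2m}$ by Schott~\cite{Sch}. These proofs rest on matrix computations specific to each group. To our knowledge, the problem has remained open for orthogonal and exceptional groups.

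The same papers show that the number of factors is bounded in terms of $G$ and $d=\dim X$, without giving a formula. Sharp bounds have been found for $d\le2$; see \cite{IK2,HKS}. For $SL_m$ with $m$ sufficiently large compared with $d$, a bound independent of $d$ follows from Dennis--Vaserstein~\cite{DV}. In the opposite direction, Phillips~\cite{Phi} obtained lower bounds of order $d/m^2$ for continuous maps into $SL_m$.

There is also a twisted problem, about automorphisms of determinant one of a vector bundle. Hultgren--Wold~\cite{HW} solved its continuous version. Ionita--Kutzschebauch~\cite{IoK} solved its holomorphic version in rank two.

\subsection{Main results}
We write $U_i=U^-$ for odd $i$ and $U_i=U^+$ for even $i$. Stein spaces may be singular and non-reduced unless we say otherwise.

\begin{Theorem}\label{thm:main}
Let $G$ be a simply connected, almost simple complex algebraic group with dual Coxeter number $h^\vee$. Let $X$ be a Stein space of dimension $d$. Every null-homotopic holomorphic map $f:X\to G$ can be written as $f=u_1\cdots u_N$ with holomorphic maps $u_i:X\to U_i$, where
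\[N=\Big\lfloor\frac{4d}{h^\vee-1}\Big\rfloor+12.\]
\end{Theorem}

The general case is deduced in Section~\ref{sec:reduction}.

\begin{Theorem}\label{thm:semisimple}
Theorem~\ref{thm:main} holds for every connected complex semisimple group $G\neq1$, with $h^\vee$ the least dual Coxeter number of its simple factors.
\end{Theorem}

An almost simple group of rank $r$ has $h^\vee-1\ge r$, so $N\le 4d/r+12$. The constants $4$ and $12$ are not claimed to be optimal. The next theorem shows that the order of growth is optimal, in $d$ and $r$ simultaneously.

\begin{Theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For every simply connected, almost simple $G$ of rank $r$ and every $d\geq1$, some polynomial map $\C^d\to G$ is not a product of fewer than $cd/r$ continuous maps with unipotent values.
\end{Theorem}

Our last result solves the twisted problem in every rank.

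\begin{Theorem}\label{thm:bundle}
Let $E$ be a holomorphic vector bundle of rank $m\ge2$ on a reduced Stein space $X$ of dimension $d$. Let $f$ be a holomorphic section of $SL(E)$ which is homotopic to the identity through continuous sections. Then $f$ is a product of $(d+1)(\lfloor 4d/(m-1)\rfloor+12)$ holomorphic automorphisms of $E$ that are unipotent on each fibre.
\end{Theorem}

\subsection{Consequences}
Let $G$ be connected and semisimple. By Grauert's Oka principle, every homotopy class of maps from a reduced Stein space to $G$ contains a holomorphic map. Theorem~\ref{thm:semisimple} therefore computes the Whitehead group.

\begin{Corollary}
Let $X$ be a reduced finite-dimensional Stein space. The subgroup of $G(\cO(X))$ generated by $U^+(\cO(X))$ and $U^-(\cO(X))$ is normal, and the quotient is the group $[X,G]$ of homotopy classes of continuous maps.
\end{Corollary}

\begin{Corollary}
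Every entire map $\C^d\to G$ is a product of $4d+12$ entire maps into $U^+$ and $U^-$.
\end{Corollary}

\subsection{Contents of the paper}
Our starting point is Ding's proof that twisted loop groups are reduced~\cite{Ding}. There, the big cell reduces a question about $G$ to the torus, and rank one identities express the torus through $U^+$ and $U^-$, whose points lift along nilpotent thickenings.

Section~\ref{sec:background} collects background. In Section~\ref{sec:problem} we apply Ding's reduction over $\cO(X)$. It shows that it is enough to factor $f$ into maps with values in \emph{Borel} subgroups. This is what makes a uniform proof possible. The product map of unipotent radicals has critical points, whereas the product map of Borel subgroups is a submersion everywhere. In Section~\ref{sec:oka} we show, again by a rank one argument, that all its fibres are Oka manifolds.

Section~\ref{sec:continuous} constructs short continuous factorizations from the Schubert cells of the loop group. Theorems~\ref{thm:bundle} and~\ref{thm:lower} are proved in Sections~\ref{sec:twisted} and~\ref{sec:lower}.

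\subsection{Acknowledgements}
Besides \cite{Ding}, we borrow the following ideas. Deforming a continuous factorization by a stratified Oka principle is the strategy of \cite{IK}. Cutting a homotopy of bounded width into short pieces goes back to \cite{Vas}, which relies on Calder--Siegel~\cite{CS}. The paths of Section~\ref{sec:continuous} come from Quillen's model of the affine building; see \cite{Mit}. Unipotent automorphisms that degenerate along a hypersurface are used in \cite{IoK}. Topological lower bounds for the length of factorizations go back to Phillips~\cite{Phi}.

\section{Background on Oka theory and loop groups}\label{sec:background}

\subsection{Oka manifolds}
Complex spaces are second countable. One of dimension $d$ can be triangulated as a locally finite simplicial complex of dimension $2d$.

\begin{Definition}
A complex manifold $Y$ is \emph{Oka} if every holomorphic map to $Y$ from a neighbourhood of a compact convex set in some $\C^q$ is a uniform limit, on that set, of entire maps $\C^q\to Y$. A \emph{spray} on $Y$ is a holomorphic vector bundle $L\to Y$ with a holomorphic map $\sigma:L\to Y$ which is the identity on the zero section.
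\end{Definition}

\begin{Lemma}[{\cite[\S5.6]{For}}]\label{lem:oka}
\textup{(i)} Let $(L_j,\sigma_j)$ be finitely many sprays on $Y$. If for each $y$ the images of the derivatives at $0$ of the maps $\sigma_j:L_{j,y}\to Y$ span $T_yY$, then $Y$ is Oka.

\textup{(ii)} Complex Lie groups and covering spaces of Oka manifolds are Oka.

\textup{(iii)} A holomorphic fibre bundle with Oka base and Oka fibre has Oka total space. \qed
\end{Lemma}

A \emph{stratification} of a reduced complex space $X$ is a finite chain $X=X_0\supset X_1\supset\dots\supset\emptyset$ of closed analytic subsets with smooth differences $X_j\setminus X_{j+1}$. The \emph{strata} are the connected components of these differences.

\begin{Theorem}[Forstneri\v c \cite{For10}; {\cite[Theorem~5.4.4]{For}}]\label{thm:okaprinciple}
Let $Z\to X$ be a holomorphic submersion onto a reduced Stein space. Suppose that $X$ has a stratification such that, over each stratum, $Z$ is a holomorphic fibre bundle with Oka fibre. If $Z\to X$ has a continuous section, then it has a holomorphic section. \qed
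\end{Theorem}

The fibres need not be connected, since one may replace $Z$ by the open subset formed by those components of the fibres that meet the given section.

\begin{Lemma}\label{lem:strata}
Given finitely many holomorphic functions on a reduced complex space of finite dimension, there is a stratification such that each function is either identically zero or nowhere zero on each stratum.
\end{Lemma}
\begin{proof}
Let $X_{j+1}$ consist of the singular locus of $X_j$ together with the zeros of each function on those irreducible components of $X_j$ where it is not identically zero. The dimension drops at each step.
\end{proof}

\subsection{Notation and conventions about Borel subgroups}
Except in Section~\ref{sec:reduction}, the group $G$ is simply connected and almost simple. We fix opposite Borel subgroups $B^\pm=TU^\pm$ and put $B_i=TU_i$. Gothic letters denote Lie algebras. The simple roots are $\alpha_1,\dots,\alpha_r$, the highest root is $\theta$, and $x_\alpha$ is the root homomorphism of a root $\alpha$. We fix a maximal compact subgroup $K$ such that $T\cap K$ is a maximal torus of $K$, and a $K$-invariant Hermitian inner product on $\fg$.

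Let $\cB=G/B^+$ be the variety of Borel subgroups, on which $G$ acts by conjugation. Let $W$ be the Weyl group, with length function $\ell$ and longest element $w_0$. We write $gB^+\xrightarrow{w}g'B^+$ if $g^{-1}g'\in B^+wB^+$, and call $w$ the \emph{relative position}. The following facts are part of the Bruhat decomposition.
\begin{enumerate}
\item[(B1)] The pairs in a given relative position form one $G$-orbit. The position $w_0$ means that the two Borel subgroups are opposite.
\item[(B2)] If $\ell(ww')=\ell(w)+\ell(w')$, forgetting $b'$ is an isomorphism from the variety of triples $b\xrightarrow{w}b'\xrightarrow{w'}b''$ to that of pairs $b\xrightarrow{ww'}b''$.
\item[(B3)] Each simple reflection $s$ defines a $\mathbb P^1$-bundle structure on $\cB$. We call its fibres \emph{$s$-lines}. One has $b\xrightarrow{s}b'$ if and only if $b$ and $b'$ are distinct points of an $s$-line.
\end{enumerate}

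\subsection{Polynomial loops}
Let $\Gr=G(\C((z)))/G(\C[[z]])$, with the direct limit of the classical topologies. Let
\[I=U^-(z\C[[z]])\,T(\C[[z]])\,U^+(\C[[z]])\]
be the Iwahori subgroup. The $I$-orbits of the points $z^\lambda$, for $\lambda\in X_*(T)$, are the cells of a CW structure on $\Gr$. The complex dimension of the orbit of $z^\lambda$ is the number of affine root spaces $\fg_\alpha z^j\subset\operatorname{Lie}I$ with $j<\alpha(\lambda)$.

Let $\Omega K$ be the space of continuous based loops $S^1\to K$. A loop is \emph{polynomial} if it extends to a morphism $\C^\times\to G$.

\begin{Theorem}[Quillen, Garland--Raghunathan; see {\cite[\S8.6]{PS}}, \cite{Mit}]\label{thm:loops}
The natural map from the set of polynomial loops in $\Omega K$ to $\Gr$ is bijective. Its inverse $\Gr\to\Omega K$ is continuous and is a homotopy equivalence. \qed
\end{Theorem}

\subsection{Reduction}\label{sec:reduction}
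Let $G$ be connected and semisimple. A null-homotopic holomorphic map to $G$ lifts to a null-homotopic holomorphic map to the universal cover, which is a product of simply connected, almost simple groups. Apply Theorem~\ref{thm:main} to each factor, pad the shorter words with $1$, and project to $G$. This gives Theorem~\ref{thm:semisimple}.

\section{Reduction of the problem}\label{sec:problem}
In this section we derive Theorem~\ref{thm:main} from Propositions~\ref{prop:oka} and~\ref{prop:continuous}. From here until the end of Section~\ref{sec:twisted}, we put
\[n=N-2=\Big\lfloor\frac{4d}{h^\vee-1}\Big\rfloor+10.\]

\subsection{Generation of the torus}
As $G$ is simply connected, the simple coroots identify $T$ with $\mathbb G_m^r$. We need a version of the torus generation in \cite[\S3]{Ding} that controls the length and respects congruences. For identities of length four, compare \cite{VSS}.

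\begin{Lemma}\label{lem:torus}
Let $R$ be a commutative $\C$-algebra and let $\delta\in R$. Let $E^\pm\subset U^\pm(R)$ be generated by the groups $x_{\pm\alpha_i}(\delta R)$. Let $t=\prod_i\alpha_i^\vee(a_i)$ with units $a_i\in1+\delta^2R$. Then $t$ lies in $E^-E^+E^-E^+$ and in $E^+E^-E^+E^-$.
\end{Lemma}
\begin{proof}
A unit $a\in1+\delta^2R$ can be written as $1+bc$ with $b,c\in\delta R$. In $SL_2(R)$ we have
\[
\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}=
\begin{pmatrix}1&0\\-c/a&1\end{pmatrix}
\begin{pmatrix}1&b\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\c&1\end{pmatrix}
\begin{pmatrix}1&-b/a\\0&1\end{pmatrix}.
\]
Hence $\alpha_j^\vee(a_j)=y_1x_1y_2x_2$ with $x_1,x_2\in x_{\alpha_j}(\delta R)$ and $y_1,y_2\in x_{-\alpha_j}(\delta R)$.

Suppose by induction that $t'=\prod_{i<j}\alpha_i^\vee(a_i)$ equals $v_1u_1v_2u_2$, where $u_1,u_2\in E^+$ and $v_1,v_2\in E^-$ involve only indices $i<j$. Let $x_1',y_1'$ be the conjugates of $x_1,y_1$ by $t'$. The root groups of $\alpha_i$ and $-\alpha_j$ commute for $i\ne j$. Therefore
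\[(y_1'v_1)(x_1'u_1)(v_2y_2)(u_2x_2)=y_1'x_1'\,t'\,y_2x_2=t'\alpha_j^\vee(a_j).\]
This proves the first assertion. For the second, apply the first to $t^{-1}$ and invert.
\end{proof}

\subsection{The big cell and nilpotent thickenings}

\begin{Lemma}\label{lem:borel}
Let $X$ be a Stein space and let $f:X\to G$ be holomorphic. Suppose that $f|_{X_\red}=g_1\cdots g_n$ with holomorphic maps $g_i:X_\red\to B_i$. Then $f=u_1\cdots u_{n+2}$ with holomorphic maps $u_i:X\to U_i$.
\end{Lemma}
\begin{proof}
Since $T$ normalizes $U^\pm$, we may assume that $g_i$ takes values in $U_i$ for $i\le n-2$. The varieties $U^\pm$ are affine spaces, and $\cO(X)\to\cO(X_\red)$ is surjective by Cartan's Theorem~B. So these $g_i$ extend to maps $u_i:X\to U_i$.

The map $(u_1\cdots u_{n-2})^{-1}f$ sends every point of $X$ into the big cell $U_{n-1}TU_n$. As the big cell is open in $G$, this map equals $vtv'$ for holomorphic maps $v,t,v'$ from $X$ to $U_{n-1},T,U_n$. Lemma~\ref{lem:torus}, with $R=\cO(X)$ and $\delta=1$, writes $t$ as a product of maps into $U_{n-1},U_n,U_{n+1},U_{n+2}$. Absorb $v$ into the first of these and $v'$ into the last.
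\end{proof}

\subsection{Reduction to Borel subgroups}
The next two statements are proved in Sections~\ref{sec:oka} and~\ref{sec:continuous}.

\begin{Proposition}\label{prop:oka}
Let $S$ be a complex manifold, and let $f:S\to G$ and $P_1,\dots,P_L:S\to\cB$ be holomorphic. Assume that the pair $(P_1,f\cdot P_L)$ and all pairs $(P_i,P_{i+1})$ have constant relative positions, and that $P_i$ and $P_{i+1}$ are opposite for some $i$. Then
\[\{(x,g_1,\dots,g_L)\mid g_i\in P_i(x),\ g_1\cdots g_L=f(x)\}\longrightarrow S\]
is a holomorphic fibre bundle whose fibre is Oka or empty.
\end{Proposition}

\begin{Proposition}\label{prop:continuous}
Let $X$ be a locally finite simplicial complex of dimension at most $2d$, and let $A$ be a subcomplex. Let $f:X\to G$ be continuous and homotopic to the constant map $1$ relative to $A$. Then $f=\exp(\tau)\exp(\xi_1)\cdots\exp(\xi_n)$ for continuous maps $\tau:X\to\ft$ and $\xi_i:X\to\fu_i$ that vanish on $A$.
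\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[Z=\{(x,g_1,\dots,g_n)\in X_\red\times B_1\times\dots\times B_n\mid g_1\cdots g_n=f(x)\}.\]
Since $\fb^-+\fb^+=\fg$, the product map $B_1\times\dots\times B_n\to G$ is a submersion. Hence so is its base change $Z\to X_\red$, which has a continuous section by Proposition~\ref{prop:continuous}.

Choose finitely many equations for the closures of the double cosets $B_1wB_n$ in $G$, and apply Lemma~\ref{lem:strata} to their pullbacks by $f$. On each stratum the relative position of $(B_1,f\cdot B_n)$ is constant. By Proposition~\ref{prop:oka} and Theorem~\ref{thm:okaprinciple}, the map $Z\to X_\red$ has a holomorphic section. Now apply Lemma~\ref{lem:borel}.
\end{proof}

\section{Products of Borel subgroups}\label{sec:oka}
In this section we prove Proposition~\ref{prop:oka}.

\subsection{Chains}
Fix $b,b'\in\cB$. For $w_1,\dots,w_q\in W$, let $C(w_1,\dots,w_q)$ be the variety of chains
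\[b=b_0\xrightarrow{w_1}b_1\xrightarrow{w_2}\cdots\xrightarrow{w_q}b_q=b'.\]
Such varieties appear in \cite{Del}, and as braid varieties in \cite{CGGLSS}.

For a simple reflection $s$, the element $s^*=w_0sw_0$ is again a simple reflection. We have $w_0=s^*\cdot(w_0s)=(w_0s)\cdot s$, and lengths add in both products. So (B2) gives isomorphisms
\begin{equation}\label{eq:slide}
C(\dots,w_0,s,\dots)\cong C(\dots,s^*,w_0s,s,\dots)\cong C(\dots,s^*,w_0,\dots).
\end{equation}
Their composite changes only the point of the chain lying between the two displayed steps.

\subsection{Sprays along projective lines}

\begin{Lemma}\label{lem:chains}
If some $w_i$ equals $w_0$, then $C=C(w_1,\dots,w_q)$ is an Oka manifold or is empty.
\end{Lemma}
\begin{proof}
By (B2) we may replace the other entries by reduced words. By \eqref{eq:slide} we may then move $w_0$ to the front. Thus $C$ is the variety of chains
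\[b\xrightarrow{w_0}c_1\xrightarrow{s_1}c_2\xrightarrow{s_2}\cdots\xrightarrow{s_l}c_{l+1}=b'\]
for simple reflections $s_1,\dots,s_l$. Choosing $c_l,c_{l-1},\dots,c_1$ in this order exhibits $C$ as an open subset of a tower of $l$ affine line bundles. So $C$ is smooth of dimension $l$. Let $F_j\subset TC$ be the common kernel of the differentials of $c_{j+1},\dots,c_l$. Then $F_0\subset\dots\subset F_l=TC$, and $F_j$ has rank $j$. By Lemma~\ref{lem:oka}(i), it suffices to find for each $j$ a spray whose derivative, at every point, has image contained in $F_j$ and not contained in $F_{j-1}$.

Apply \eqref{eq:slide} $j-1$ times to move $w_0$ to the right, and then split $w_0$ as $(w_0s_j)\cdot s_j$. This gives an isomorphism
\[C\cong C(s_1^*,\dots,s_{j-1}^*,w_0s_j,s_j,s_j,s_{j+1},\dots,s_l)\]
which does not alter $c_j,\dots,c_{l+1}$. A chain on the right-hand side contains a segment
\[a\xrightarrow{s_j}c_j\xrightarrow{s_j}c_{j+1}.\]
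By (B3), these three points lie on one $s_j$-line $\mathbb P$, and we still have a chain if we replace $c_j$ by any point of $\mathbb P\setminus\{a,c_{j+1}\}$. The points $a$ and $c_{j+1}$ may coincide.

Since $T_{\mathbb P}$ has degree $2$, the space $H^0(\mathbb P,T_{\mathbb P}(-a-c_{j+1}))$ has dimension one in either case. These spaces form a holomorphic line bundle $L_j$ on $C$. A nonzero vector field $v$ in this space vanishes only at $a$ and $c_{j+1}$. Its time-one flow $\exp(v)$ is an automorphism of $\mathbb P$ which preserves $\mathbb P\setminus\{a,c_{j+1}\}$. Replacing $c_j$ by $\exp(v)(c_j)$ therefore defines a spray $L_j\to C$. The spray fixes $c_{j+1},\dots,c_l$, and it moves $c_j$ with initial velocity $v(c_j)\ne0$, as required.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition~\ref{prop:oka}]
Given a point $(x,g_1,\dots,g_L)$, put $h_i=g_1\cdots g_i$ and $b_i=h_i\cdot P_i(x)$. Then
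\begin{equation}\label{eq:chain}
\begin{gathered}
b_1=P_1(x),\qquad b_L=f(x)\cdot P_L(x),\\
h_i\cdot(P_i(x),P_{i+1}(x))=(b_i,b_{i+1})\quad(1\le i<L).
\end{gathered}
\end{equation}
Conversely, take $b_1,\dots,b_L$ and $h_1,\dots,h_{L-1}$ satisfying \eqref{eq:chain}, and put $h_0=1$ and $h_L=f(x)$. Then $g_i=h_{i-1}^{-1}h_i$ normalizes $P_i(x)$, hence belongs to it. So our space is isomorphic over $S$ to the space of solutions of \eqref{eq:chain}.

By (B1), the fibre over $x$ is a principal bundle under $\prod_i(P_i(x)\cap P_{i+1}(x))$ over a variety of chains as in Lemma~\ref{lem:chains}. It is therefore Oka or empty, by Lemma~\ref{lem:oka}.

It remains to prove local triviality near a point $x_0$. By (B1) there are holomorphic maps $a,a_1,\dots,a_{L-1}$ from a neighbourhood of $x_0$ to $G$ with the following property: $a(x)$ carries the value of $(P_1,f\cdot P_L)$ at $x_0$ to its value at $x$, and $a_i(x)$ does the same for $(P_i,P_{i+1})$. The substitution $b_i\mapsto a^{-1}\cdot b_i$, $h_i\mapsto a^{-1}h_ia_i$ is a holomorphic trivialization.
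\end{proof}

\section{Continuous factorization}\label{sec:continuous}
In this section we prove Proposition~\ref{prop:continuous}. Put
\[\beta_0=2+\frac{d}{h^\vee-1},\qquad\text{so that}\qquad 4\beta_0<n-1.\]

\subsection{Paths of bounded frequency}

\begin{Definition}
Let $\cP$ be the space of continuous maps $\gamma:\R\to K$ with $\gamma(0)=1$ and $\gamma(t+1)=\gamma(1)\gamma(t)$. For real $\beta\ge0$, let $\cP^\beta$ consist of those $\gamma$ for which $\Ad\gamma(t)$ is a finite sum $\sum_\nu A_\nu e^{2\pi i\nu t}$, with $A_\nu\in\operatorname{End}(\fg)$ and real frequencies $|\nu|\le\beta$. A subscript $\kappa\in K$ imposes the condition $\gamma(1)=\kappa$.
\end{Definition}

Restriction to $[0,1]$ identifies $\cP$ with the based path space of $K$.

\begin{Lemma}\label{lem:bernstein}
If $\gamma\in\cP^\beta$ and $4\beta|t-t'|<1$, then $\gamma(t')^{-1}\gamma(t)$ lies in both $U^-TU^+$ and $U^+TU^-$.
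\end{Lemma}
\begin{proof}
Bernstein's inequality states that $\sup|F'|\le2\pi\beta\sup|F|$ for an exponential sum $F$ on $\R$ with frequencies in $[-\beta,\beta]$. Apply it to the matrix coefficients of $\Ad\gamma$. For a unit vector $v\in\fg$, it shows that the curve $\Ad\gamma(t)v$ moves on the unit sphere with speed at most $2\pi\beta$. Between $t'$ and $t$ it travels less than $\pi/2$. Thus $g=\gamma(t')^{-1}\gamma(t)$ satisfies $\operatorname{Re}\langle\Ad(g)v,v\rangle>0$ for all $v\neq0$.

Since $\fu^-$ is orthogonal to $\fb^+$, we get $\Ad(g)\fb^+\cap\fu^-=0$. For $g\in B^-wB^+$, this intersection has dimension $\ell(w)$. Hence $g\in B^-B^+$. The other assertion is symmetric.
\end{proof}

\begin{Lemma}\label{lem:trivial}
Let $\kappa\in K$ and $\epsilon>0$. Over some neighbourhood $O$ of $\kappa$, the map $\cP\to K$, $\gamma\mapsto\gamma(1)$, has a trivialization $O\times\cP_\kappa\cong\cP|_O$ which, in both directions and for all $\beta$, takes paths in $\cP^\beta$ to paths in $\cP^{\beta+\epsilon}$.
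\end{Lemma}
\begin{proof}
Let $\mathfrak z\subset\mathfrak k$ be the fixed space of $\Ad\kappa$. The map $(\zeta,\eta)\mapsto\kappa'=e^\zeta e^\eta\kappa e^{-\zeta}$ from $\mathfrak z^\perp\times\mathfrak z$ to $K$ is a local diffeomorphism at $0$. Send $\gamma\in\cP_\kappa$ to the path $e^\zeta e^{t\eta}\gamma(t)e^{-\zeta}$. This path lies in $\cP_{\kappa'}$, because $e^{t\eta}$ commutes with $\kappa$. This operation and its inverse shift frequencies by at most $\|\ad\eta\|/2\pi$, which is less than $\epsilon$ if $O$ is small.
\end{proof}

\subsection{Schubert cells}

\begin{Lemma}\label{lem:connected}
For $\kappa\in K$ and $\beta\ge\beta_0$, the pair $(\cP_\kappa,\cP_\kappa^\beta)$ is $2d$-connected.
\end{Lemma}
\begin{proof}
After conjugation, $\kappa=\exp(2\pi iy)$ with $y\in X_*(T)\otimes\R$ and $0\le\alpha(y)\le1$ for all positive roots $\alpha$. The formula $\gamma(t)=\exp(2\pi ity)\,\omega(e^{2\pi it})$ identifies paths $\gamma\in\cP_\kappa$ with loops $\omega\in\Omega K$.

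If $\gamma\in\cP^\beta_\kappa$, then $\Ad\omega$ is a Laurent polynomial. So $\omega$ is polynomial, because $G\to\Ad(G)$ is a finite covering. For polynomial $\omega$, the set of frequencies of $\Ad\gamma$ is symmetric about $0$, since $\Ad\gamma(t)$ preserves the real form $\mathfrak k$. Therefore $\gamma\in\cP_\kappa^\beta$ if and only if $\omega$ is polynomial and
\[\Ad(\omega)\,\fg[[z]]\subset\Lambda:=\prod_{\alpha(y)+j\ge-\beta}\fg_\alpha z^j.\]
Here $j\in\mathbb Z$, and $\alpha$ runs over the roots and $0$. The inequalities on $y$ show that $I$ preserves $\Lambda$. So the displayed condition defines a closed $I$-stable subset of $\Gr$. It is the finite subcomplex formed by the cells of those $z^\lambda$ with $|\alpha(y+\lambda)|\le\beta$ for all roots $\alpha$. By Theorem~\ref{thm:loops}, it suffices to show that every other cell has complex dimension greater than $d$.

Put $\eta=y+\lambda$. We have $\fg_\alpha z^j\subset\operatorname{Lie}I$ whenever $j>-\alpha(y)$. Counting the integers $j$ with $-\alpha(y)<j<\alpha(\lambda)$, we find that the cell of $z^\lambda$ has dimension at least
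\[\sum_\alpha\max(\alpha(\eta)-1,0).\]
This sum over all roots is $W$-invariant in $\eta$, so we may replace $\eta$ by its dominant conjugate. For a cell outside our subcomplex, we then have $\theta(\eta)>\beta$.

The sum of $\langle\alpha,\theta^\vee\rangle$ over the positive roots is $2(h^\vee-1)$. So exactly $2(h^\vee-2)$ positive roots satisfy $\langle\alpha,\theta^\vee\rangle=1$, and they form $h^\vee-2$ pairs $\{\alpha,\theta-\alpha\}$. These pairs and $\theta$ contribute at least
\[(h^\vee-2)(\theta(\eta)-2)+\theta(\eta)-1>(h^\vee-1)(\beta-2)\ge d.\qedhere\]
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition~\ref{prop:continuous}]
Use the Iwasawa decomposition $G=K\exp(\mathfrak a)U_n$, where $\mathfrak a=i\operatorname{Lie}(T\cap K)$. The last two components of $f$ can be absorbed into $\exp(\tau)$ and $\exp(\xi_n)$, since $T$ normalizes $U^\pm$. So we may assume that $f$ and its null-homotopy take values in $K$. The null-homotopy is a lift $\gamma:X\to\cP$ of $f$ which equals the constant path on $A$.

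Choose $\epsilon>0$ such that $\beta=\beta_0+(4d+1)\epsilon$ satisfies $4\beta<n-1$. Subdivide $X$ so that $f$ maps each closed simplex into a neighbourhood $O$ as in Lemma~\ref{lem:trivial}.

By induction on $j\le 2d$, we deform $\gamma$ through lifts of $f$, relative to $A$, so that it maps the $j$-skeleton into $\cP^{\beta_0+(2j+1)\epsilon}$. Let $\Delta$ be a $j$-simplex not in $A$. In the trivialization of Lemma~\ref{lem:trivial}, the restriction of $\gamma$ to $\Delta$ becomes a map of pairs
\[(\Delta,\partial\Delta)\to(\cP_\kappa,\cP_\kappa^{\beta_0+2j\epsilon}).\]
Lemma~\ref{lem:connected} deforms it into the subspace, relative to $\partial\Delta$. Undoing the trivialization costs one more $\epsilon$. The resulting homotopy on the union of $A$ and the $j$-skeleton extends to $X$, because $\cP\to K$ is a fibre bundle. At the end of the induction, $\gamma(X)\subset\cP^\beta$.

Put $t_i=i/(n-1)$ and $\kappa_i=\gamma(t_{i-1})^{-1}\gamma(t_i)$, so that $f=\kappa_1\cdots\kappa_{n-1}$. By Lemma~\ref{lem:bernstein}, the maps $\gamma(t_{i-1})^{-1}\gamma(t)$ for $t\in[t_{i-1},t_i]$ form a homotopy from $1$ to $\kappa_i$ inside $U_iTU_{i+1}$, relative to $A$. Hence $\kappa_i=v_i\exp(\tau_i)v_i'$ for continuous maps $v_i,\tau_i,v_i'$ into $U_i,\ft,U_{i+1}$ that are trivial on $A$. Merge $v_i'$ with $v_{i+1}$ and move the torus factors to the left. Since $\exp:\fu_i\to U_i$ is an isomorphism, this gives the assertion.
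\end{proof}

\section{The twisted problem}\label{sec:twisted}
In this section we prove Theorem~\ref{thm:bundle}. Here $G=SL_m$, so $h^\vee=m$, and $B^\pm$ are the triangular subgroups.

\subsection{Degenerating frames}

\begin{Lemma}\label{lem:frames}
There are functions $\delta_0,\dots,\delta_d\in\cO(X)$ without common zero, and homomorphisms $\phi_j:\cO^m\to E$ and $\psi_j:E\to\cO^m$, such that $\psi_j\phi_j=\delta_j\cdot\mathrm{id}$ and $\psi_j$ vanishes at every zero of $\delta_j$.
\end{Lemma}
\begin{proof}
Let $Y$ be the common zero set of $\delta_0,\dots,\delta_{j-1}$. Choose a closed discrete subset of $Y$ meeting every irreducible component. By Cartan's Theorem~B there are $\phi_j:\cO^m\to E$ and $\chi:E\to\cO^m$ which are invertible at the points of this subset. Let $D$ and $M$ be the determinant and the adjugate of $\chi\phi_j$. Put $\delta_j=D^2$ and $\psi_j=DM\chi$. The dimension of $Y$ drops at each step, until $Y$ is empty.
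\end{proof}

Let $\Gamma_j\subset SL_m(\cO(X))$ be the subgroup of matrices of the form $g=1+\delta_jM$. Put $\iota_j(g)=1+\phi_jM\psi_j$. This equals $\phi_jg\phi_j^{-1}$ where $\delta_j\ne0$, and equals $1$ where $\delta_j=0$. So $\iota_j$ is a well-defined homomorphism from $\Gamma_j$ to the group of holomorphic sections of $SL(E)$, and it preserves unipotence.

For $0\le j\le d$, $1\le i\le n$ and $(x,\tau,\xi)\in X\times\ft\times\fu_i$, put
\[\lambda_{ji}(x,\tau,\xi)=\exp(\delta_j\phi_j\tau\psi_j)\exp(\delta_j\phi_j\xi\psi_j)\in SL(E_x).\]
This is the value at $x$ of $\iota_j(\exp(\delta_j^2\tau)\exp(\delta_j^2\xi))$. Let $Z$ be the space of tuples $(x,(\tau_{ji},\xi_{ji})_{j,i})$ satisfying
\[\prod_{j=0}^d\prod_{i=1}^n\lambda_{ji}(x,\tau_{ji},\xi_{ji})=f(x).\]

\subsection{Sections of $Z$}

\begin{Lemma}\label{lem:twistedcont}
The map $Z\to X$ has a continuous section.
\end{Lemma}
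\begin{proof}
Let $f_t$ be a homotopy with $f_0=1$ and $f_1=f$. Choose a continuous partition of unity $(\rho_j)$ with $\operatorname{supp}\rho_j\subset\{\delta_j\ne0\}$. In a sufficiently fine triangulation of $X$, there are subcomplexes $A_j$ such that $A_j$ is a neighbourhood of $\{\delta_j=0\}$ and $\rho_j=0$ on $A_j$.

Put $\sigma_j=\rho_0+\dots+\rho_{j-1}$ and $F_{j,t}=f_{\sigma_j}^{-1}f_{\sigma_j+t\rho_j}$. Then $f=F_{0,1}\cdots F_{d,1}$. Extended by $1$ across $\{\delta_j=0\}$, the family $\phi_j^{-1}F_{j,t}\phi_j$ is a homotopy of maps $X\to SL_m$ which starts at $1$ and is constant on $A_j$. Apply Proposition~\ref{prop:continuous} to its end point. The resulting maps $\tau,\xi_i$ vanish on $A_j$, so they are $\delta_j^2$ times continuous maps. These continuous maps, together with $\tau_{ji}=0$ for $i>1$, form a section.
\end{proof}

\begin{Lemma}\label{lem:twistedhol}
The map $Z\to X$ has a holomorphic section.
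\end{Lemma}
\begin{proof}
If $\delta_j(x)\ne0$, then $\lambda_{ji}(x,\cdot,\cdot)$ is the universal covering of the Borel subgroup $P_{ji}(x)=\phi_jB_i\phi_j^{-1}$ of $SL(E_x)$. If $\delta_j(x)=0$, it is constant. For every $x$ some $\delta_j(x)$ is nonzero, and then $P_{j1}(x)$ and $P_{j2}(x)$ are opposite. Hence $Z\to X$ is a submersion.

Apply Lemma~\ref{lem:strata} to the functions $\delta_j$ and to all minors of the matrices $\psi_j\phi_{j'}$ and $\psi_jf\phi_{j'}$. Let $S$ be a ball in a stratum, and trivialize $E$ over $S$. The set $J=\{j\mid\delta_j\ne0\}$ is constant on $S$. The Bruhat cell of an invertible matrix is determined by which of its minors vanish. So the sequence of all $P_{ji}$ with $j\in J$, in lexicographic order, satisfies the hypotheses of Proposition~\ref{prop:oka}.

After shrinking $S$, the bundle in that proposition is $S\times F$ with $F$ Oka. The variables with $j\notin J$ are unconstrained. Thus $Z|_S$ is a covering space of $S\times F\times\C^q$ for some $q$. As $S$ is contractible, $Z|_S\cong S\times\widetilde F\times\C^q$ for a covering space $\widetilde F$ of $F$. The fibre is Oka by Lemma~\ref{lem:oka}. We conclude by Lemma~\ref{lem:twistedcont} and Theorem~\ref{thm:okaprinciple}.
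\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
Take a holomorphic section of $Z$ and collect the torus factors belonging to each $j$. This gives $f=\iota_0(g_0)\cdots\iota_d(g_d)$, where each $g_j$ has the form
\[g_j=u_1\cdots u_{n-1}\exp(\delta_j^2\tau)\,u_n\]
with $u_i\in\Gamma_j\cap U_i(\cO(X))$ and $\tau:X\to\ft$ holomorphic. Apply Lemma~\ref{lem:torus} with $\delta=\delta_j$ to the torus factor. It shows that $g_j$ is a product of $n+2$ unitriangular elements of $\Gamma_j$. Their images under $\iota_j$ are unipotent.
\end{proof}

\section{The lower bound}\label{sec:lower}
In this section we prove Theorem~\ref{thm:lower}.

\subsection{Loops in a Stiefel variety}
Fix a representation $G\to SL_m$ and an integer $1\le p<m$. Let $V$ be the space of complex $m\times p$ matrices of rank $p$, with a base point $v_0$. It is homotopy equivalent to $SU(m)/SU(m-p)$, hence simply connected. Define $\pi:G\to V$ by $\pi(g)=gv_0$.

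\begin{Lemma}\label{lem:lower}
Suppose that $\pi_{e+1}(G)\otimes\Q\to\pi_{e+1}(V)\otimes\Q$ is nonzero for some even $e$ with $2\le e<2m$. Then some polynomial map $\C^d\to G$ is not a product of fewer than $d/(6mp)$ continuous maps with unipotent values.
\end{Lemma}
\begin{proof}
Put $q=\lfloor d/(e+1)\rfloor$. If $q=0$, any map other than $1$ will do. So assume $q\ge1$, which gives $d<3qe$.

Choose a map $S^e\to\Omega G$ whose class $a\in\pi_e(\Omega V)\otimes\Q$ is nonzero. Concatenation of $q$ copies gives a family of loops $\gamma_z\in\Omega G$ indexed by $z\in\Sigma=(S^e)^q$. By the Milnor--Moore theorem~\cite{MM}, the algebra $H_*(\Omega V;\Q)$ is the enveloping algebra of $\pi_*(\Omega V)\otimes\Q$. As $e$ is even, $a^q\ne0$. Thus the map $\Sigma\to\Omega V$, $z\mapsto\pi\gamma_z$, is nonzero on $H_{qe}(-;\Q)$.

Let $D=\{tz\mid z\in\Sigma,\ 0\le t\le1\}\subset\R^{q(e+1)}\subset\C^d$ be the cone over $\Sigma$. Define $f_0:D\to G$ by $f_0(tz)=\gamma_z(t)$. By Proposition~\ref{prop:continuous} and Lemma~\ref{lem:torus}, the map $f_0$ is a finite product of continuous maps into $U^\pm$. Approximate their logarithms by polynomials. We obtain a polynomial map $f:\C^d\to G$ such that, for each $x\in D$, the segment from $f(x)v_0$ to $f_0(x)v_0$ lies in $V$.

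Suppose that $f=u_1\cdots u_L$ with continuous unipotent-valued maps $u_i$. We let them act on $\C^m$ and put
\[R_x(s)=\prod_{i=1}^L\big(1+s(u_i(x)-1)\big)\,v_0\qquad(0\le s\le1).\]
Each factor is unipotent, so $R_x$ is a path in $V$ from $v_0$ to $f(x)v_0$. Following it by the segment above, we get a lift of $\pi f_0$ to the based path space of $V$. A second lift sends $tz$ to the path $s\mapsto\pi\gamma_z(st)$. Since $D$ is contractible and $\Omega V$ is path connected, the two lifts are homotopic through lifts. On $\Sigma$ we have $f_0=1$, so they restrict to homotopic maps $\Sigma\to\Omega V$.

The first of these maps factors through the space of matrix polynomials $R$ of degree at most $L$ such that $R(0)=v_0$ and both $R([0,1])$ and the segment $[R(1),v_0]$ lie in $V$. This space is an open subset of $\C^{Lmp}$, so it has no homology in degrees above $2Lmp$. Hence $2Lmp\ge qe>d/3$.
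\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose first that $G$ is classical of rank $r\ge4$. Take the standard representation, so that $5\le m\le2r+1$, and take $p=3$. Let $j$ be the even number among $m-1$ and $m-2$.

The $j$-th Chern class of the representation is indecomposable in $H^*(BG;\Q)$. Indeed, up to sign it is one of the usual Chern or Pontryagin generators. Dually, the map $\pi_{2j-1}(G)\otimes\Q\to\pi_{2j-1}(SU(m))\otimes\Q$ is nonzero. The target injects into $\pi_{2j-1}(V)\otimes\Q$, because $\pi_{2j-1}(SU(m-3))\otimes\Q=0$. So Lemma~\ref{lem:lower} applies with $e=2j-2$ and gives the bound $d/(18m)\ge d/(54r)$.

Only finitely many groups remain. For each of them take a nontrivial representation, $p=m-1$ and $e=2$. Then $V\simeq SU(m)$, and the map on $\pi_3$ is multiplication by the Dynkin index, which is nonzero. So Lemma~\ref{lem:lower} applies again, and we decrease $c$ accordingly.
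\end{proof}

\end{document}
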